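\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{organisation}{Organisation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Smoothing estimates in bounded domains]{Smoothing estimates for the kinetic transport equation in bounded domains at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much regularity is gained, up to the boundary, by velocity averages of the kinetic transport equation with specular reflection. For data in $L^p$ and averages in $L^q_tL^r_x$ with $r\ge p$, we find the optimal exponent in every bounded smooth domain, with no convexity assumption. The estimate holds at the critical regularity, except possibly at one point where we prove a restricted version. The main ingredient is an endpoint Strichartz estimate for the billiard flow, which we obtain from compensated integrability and a new one-dimensional inequality.
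\end{abstract}

\maketitle

\section{Introduction}

A solution $F(x,v,t)$ of the kinetic transport equation $(\partial_t+v\cdot\nabla)F=0$ is no smoother than its initial data, but its velocity averages are. In the whole space the gain in $L^2$ is half a derivative \cite{GLPS}. There is also an $L^p$ theory \cite{DLM}, and there are Strichartz estimates which express a gain of integrability \cite{CP}, \cite{KT}, \cite{BBGL1}. Following Bournaveas--Perthame \cite{BP} and Bennett--Bez--Guti\'errez--Lee \cite{BBGL2}, the mixed-norm smoothing estimates for $L^2$ data were completely characterised by Bez, Cunanan and Lee \cite{BCL}, including the critical regularity.

Kinetic models are often posed in a container, and here we ask for such a characterisation in that setting. The reduction to a Fourier multiplier used in \cite{BBGL2} and \cite{BCL} is no longer available. A trajectory may hit the wall arbitrarily often in unit time, and the reflected rays form caustics. The answer also changes.

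Throughout, $d\ge2$, $\Omega\subset\R^d$ is a bounded domain with smooth boundary, and $\B$ is the unit ball of $\R^d$. Let $\Phi_t$ be the billiard flow: particles move freely in $\Omega$, and at the boundary $v$ is replaced by $v-2(v\cdot n)n$, where $n$ is the unit normal. Almost every trajectory is defined for all time and has finitely many reflections in bounded time intervals, and $\Phi_t$ preserves the Lebesgue measures on $\Omega\times\B$ and $\Omega\times\Sph$ (see \cite[Chapter 6]{CFS}). The solution with data $f$ and specular reflection, and its velocity average, are
\[
F(x,v,t)=f(\Phi_{-t}(x,v)),\qquad \rho f(x,t)=\int_{\B}F(x,v,t)\dd v.
\]
Write $\Delta_hu(x)=u(x+h)-u(x)$ and $\Omega_h=\Omega\cap(\Omega-h)$. For $\beta\ge0$ we consider the estimate
\begin{equation}\label{e:main}
\|\rho f\|_{L^q_tL^r_x([0,1]\times\Omega)}+\sup_{h\neq0}|h|^{-\beta}\|\Delta_h\rho f\|_{L^q_tL^r_x([0,1]\times\Omega_h)}\le C\|f\|_{L^p(\Omega\times\B)}.
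\end{equation}
For $\beta=0$ this is a Strichartz estimate. For $\beta>0$ it expresses a gain of $\beta$ derivatives, up to the boundary, in the Besov--Nikolskii sense. Put
\[
\delta=\frac1p-\frac1r,\qquad
\beta^*=\min\bigg\{\frac1{2p'}-\delta,\ \frac1q-d\delta,\ \frac1p-d\delta\bigg\}.
\]

\begin{theorem}[Specular reflection]\label{t:main}
Suppose $1\le p\le r\le\infty$, $1\le q\le\infty$ and $\beta\ge0$.
\begin{enumerate}
\item Suppose $(p,r,\beta)\ne(3,3,\frac13)$. Then \eqref{e:main} holds if and only if $\beta\le\beta^*$.
\item Suppose $(p,r,\beta)=(3,3,\frac13)$. Then \eqref{e:main} holds with $L^{3,1}$ in place of $L^3$ on the right-hand side if and only if $\beta\le\beta^*$, that is, $q\le3$.
\end{enumerate}
\end{theorem}

In particular, the range does not depend on the domain, and the largest possible gain is one third of a derivative. The last two terms in $\beta^*$ come from interior examples. The first is caused by whispering gallery trajectories, which creep along a convex part of the boundary. The central case of Theorem \ref{t:main} is the following, in which all three terms vanish.

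\begin{theorem}[Endpoint Strichartz estimate]\label{t:endpoint}
Let $p_0=\frac{d+2}{d}$ and $r_0=\frac{d+2}{d-1}$. Then
\[
\|\rho f\|_{L^{p_0}_tL^{r_0}_x([0,1]\times\Omega)}\le C\|f\|_{L^{p_0}(\Omega\times\B)}.
\]
\end{theorem}

For $p=r=2$ the boundary halves the classical gain, and we reach the critical exponent in the Sobolev scale as well.

\begin{theorem}[$L^2$ data]\label{t:L2}
We have
\[
\|\rho f\|_{L^4([0,1];H^{1/4}(\Omega))}\le C\|f\|_{L^2(\Omega\times\B)}.
\]
The exponent $4$ cannot be increased, and $\frac14$ cannot be increased even if $L^4$ is replaced by $L^1$.
\end{theorem}

Averaging lemmas up to the boundary go back to \cite{GLPS}, where a norm of the incoming trace appears on the right-hand side; see also \cite{CCHS}. Under specular reflection the trace is not part of the data, and it counts a particle once for each reflection. The exponent $\frac14$ is familiar from transport with a force term \cite{DL}, to which reflection is formally related by flattening the boundary. Strichartz estimates for transport by variable metrics were studied by Salort \cite{Salort}. For waves, the loss caused by glancing rays and caustics has been studied in depth; see \cite{BSS} and \cite{ILP}. We are not aware of an earlier determination of the range of \eqref{e:main} in any bounded domain, even for $\beta=0$.

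Our proof of Theorem \ref{t:endpoint} needs no information about caustics. It uses two properties of the flow, besides preservation of measure. First, the direction of a trajectory has bounded total variation, which allows us to apply Serre's compensated integrability \cite{Serre1}, \cite{Serre2}. Second, changing the speed does not change the path. Serre's kinetic applications use tensors in space-time and give pure norms. We use his inequality in space only, and treat time by a one-dimensional inequality along each path. This is how we reach a mixed norm with $q<r$. In the estimates with $\beta>0$ we localise time according to the angle with the boundary, in the spirit of \cite{BSS}.

We do not know whether $L^{3,1}$ can be replaced by $L^3$ in Theorem \ref{t:main}(2). We do not treat $r<p$, averages over the sphere, or the hyperbolic derivatives of \cite{BCL}.

\begin{organisation}
In Section \ref{s:reduction} we reduce the positive part of Theorem \ref{t:main} to the cases $\beta=0$ and $r=p$. These are proved in Sections \ref{s:endpoint} and \ref{s:diagonal}, and the latter also contains the proof of Theorem \ref{t:L2}. Section \ref{s:necessary} gives the necessary conditions.
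\end{organisation}

\section{Reduction to two critical cases}\label{s:reduction}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\Omega$ and the exponents, and $A\sim B$ if also $B\lesssim A$. Norms of $\Delta_h\rho f$ are always taken over $[0,1]\times\Omega_h$. Besides Theorem \ref{t:endpoint}, we need the following.

\begin{theorem}[The case $r=p$]\label{t:diagonal}
For all $h\in\R^d$,
\begin{align}
\|\Delta_h\rho f\|_{L^{2p'}_tL^p_x}&\lesssim|h|^{\frac1{2p'}}\|f\|_p&&(1<p<3),\label{e:below}\\
\|\Delta_h\rho f\|_{L^p_{t,x}}&\lesssim|h|^{\frac1p}\|f\|_p&&(3<p<\infty),\label{e:above}\\
\|\Delta_h\rho f\|_{L^3_{t,x}}&\lesssim|h|^{\frac13}\|f\|_{L^{3,1}}.\label{e:three}
\end{align}
\end{theorem}

\begin{proof}[Proof of sufficiency in Theorem \ref{t:main}]
The inequalities
\[
\delta\ge0,\qquad\beta\ge0,\qquad\beta+\delta\le\frac1{2p'},\qquad\beta+d\delta\le\frac1p
\]
describe a closed tetrahedron $\mathfrak T$ in the variables $(\frac1p,\delta,\beta)$, with vertices
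\[
P_1=(0,0,0),\quad P_2=(1,0,0),\quad P_3=\big(\tfrac d{d+2},\tfrac1{d+2},0\big),\quad P_4=\big(\tfrac13,0,\tfrac13\big).
\]
By H\"older's inequality in time we may assume $\frac1q=\beta+d\delta$, which is an affine function on $\mathfrak T$.

The operator $\rho$ maps $L^\infty$ to $L^\infty_{t,x}$, and $L^1$ to $L^\infty_tL^1_x$ since $\Phi_t$ preserves measure. These are the estimates at $P_1$ and $P_2$, and Theorem \ref{t:endpoint} is the estimate at $P_3$. The Riesz--Thorin theorem for mixed norms gives \eqref{e:main} on the face $\beta=0$. If $(\frac1p,\delta,\beta)\in\mathfrak T$ then $(\frac1p,\delta,0)\in\mathfrak T$, so this also controls the first term of \eqref{e:main} on all of $\mathfrak T$.

Now fix $h$. We must show that $\Delta_h\rho:L^p\to L^q_tL^r_x$ has norm $O(|h|^\beta)$. On the open edges $P_2P_4$ and $P_1P_4$ this is \eqref{e:below} and \eqref{e:above}. On the open edge $P_3P_4$ we have $q=p\le r$, and we use real interpolation between Theorem \ref{t:endpoint} and \eqref{e:three}. If $\frac1p=\frac{1-\vartheta}{p_0}+\frac\vartheta3$ and $\frac1r=\frac{1-\vartheta}{r_0}+\frac\vartheta3$, then
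\[
(L^{p_0},L^{3,1})_{\vartheta,p}=L^p,\qquad
(L^{p_0}_tL^{r_0}_x,L^3_tL^3_x)_{\vartheta,p}=L^p_tL^{r,p}_x\subset L^p_tL^r_x
\]
(see \cite{BL}, \cite{LP}), and the resulting norm is $O(|h|^{\vartheta/3})$, as required. The convex hull of these three open edges and the face $\beta=0$ is $\mathfrak T\setminus\{P_4\}$. Another application of the Riesz--Thorin theorem gives part (1), and \eqref{e:three} gives part (2).
\end{proof}

\section{Proof of Theorem \ref{t:endpoint}: the critical case $\beta=0$}\label{s:endpoint}

Fix $\phi\in C^\infty(\R^d)$ which is positive in $\Omega$, negative outside $\overline\Omega$, constant outside a compact set, and such that $\nabla\phi\ne0$ on $\partial\Omega$. For $z\in\Omega\times\Sph$, let $\gamma_z(s)$ be the position component of $\Phi_sz$. Thus $\gamma_z$ is a broken ray parametrised by arclength. We set
\[
m=\frac{d+2}4\ge1,\qquad\text{so that}\qquad p_0'=2m,\quad r_0'=\frac{4m}3.
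\]

\subsection{Outline}
The adjoint of $\rho$ integrates a function over trajectories in space-time. We specify a trajectory by its path, its speed and its starting time. The first proposition below handles the paths, and the second handles the other two parameters.

\begin{proposition}[Broken ray transform]\label{p:broken}
For $W\ge0$ on $\Omega$,
\[
\bigg\|\int_0^2W(\gamma_z(s))\dd s\bigg\|_{L^{p_0'}(\Omega\times\Sph)}\lesssim\|W\|_{L^{r_0'}(\Omega)}.
\]
\end{proposition}

Let $M$ be the Hardy--Littlewood maximal operator in the variable $t$, and let $M_mg=(M(g^m))^{1/m}$.

\begin{proposition}[Dispersion along a path]\label{p:line}
For $g\ge0$ on $[0,2]\times\R$,
\[
\int_1^2\!\!\int_\R\bigg(\int_0^2g(s,t+as)\dd s\bigg)^{2m}\dd t\dd a\lesssim\int_\R\bigg(\int_0^2M_mg(s,t)\dd s\bigg)^{2m}\dd t.
\]
\end{proposition}

On the right-hand side the integral in $s$ is taken at a single time, so Proposition \ref{p:broken} can be applied for each $t$ separately. It is essential that the maximal function has exponent $m$ rather than $2m$, since $m<r_0'<2m$.

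\subsection{The broken ray transform}
We use the following inequality, in which $\operatorname{Div}$ is the row-wise divergence and $\|\cdot\|_{\mathcal M}$ is the total variation norm of a measure.

\begin{theorem}[Serre \cite{Serre1}, \cite{Serre2}]\label{t:serre}
Let $A$ be an integrable, compactly supported field of positive semidefinite symmetric $d\times d$ matrices on $\R^d$, such that $\operatorname{Div}A$ is a finite measure. Then
\[
\int_{\R^d}(\det A)^{\frac1{d-1}}\dd x\le C_d\|\operatorname{Div}A\|_{\mathcal M}^{\frac d{d-1}}.
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{p:broken}]
We first observe that
\begin{equation}\label{e:variation}
\text{the total variation of $\gamma_z'$ on $[0,2]$ is $O(1)$, uniformly in $z$.}
\end{equation}
Indeed, the bounded function $\gamma_z'\cdot\nabla\phi(\gamma_z)$ has bounded derivative between reflections. At a reflection it jumps upwards by $|\nabla\phi|$ times the length of the jump of $\gamma_z'$.

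Let $g\ge0$ be bounded on $\Omega\times\Sph$, and put
\[
G=\int_0^2g\circ\Phi_{-s}\dd s,\qquad K=\int_0^2g^{p_0}\circ\Phi_{-s}\dd s,
\]
so that $G^{p_0}\lesssim K$. By duality and invariance of measure, it suffices to prove
\begin{equation}\label{e:brokendual}
\bigg\|\int_{\Sph}G(\cdot,\omega)\dd\omega\bigg\|_{L^{r_0}(\Omega)}\lesssim\|g\|_{p_0}.
\end{equation}
Define $A(x)=\int_{\Sph}K(x,\omega)\,\omega\otimes\omega\dd\omega$ in $\Omega$, and $A=0$ elsewhere. For a vector field $\Psi\in C_c^\infty(\R^d;\R^d)$,
\[
\int_{\R^d}\sum_{i,j}A_{ij}\partial_j\Psi_i\dd x=\int g(z)^{p_0}\int_0^2\gamma_z'(s)\cdot\frac{\mathrm d}{\mathrm ds}\Psi(\gamma_z(s))\dd s\dd z.
\]
By integration by parts and \eqref{e:variation}, the inner integral is $O(\|\Psi\|_\infty)$. Hence
\begin{equation}\label{e:div}
\|\operatorname{Div}A\|_{\mathcal M}\lesssim\|g\|_{p_0}^{p_0}.
\end{equation}

Next let $H$ be a positive definite matrix. Computing the volume of the ellipsoid $\{y:Hy\cdot y\le1\}$ in polar coordinates gives
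\[
\int_{\Sph}(H\omega\cdot\omega)^{-\frac d2}\dd\omega=|\Sph|(\det H)^{-\frac12}.
\]
Since $p_0'/p_0=\frac d2$, H\"older's inequality yields
\begin{align*}
\int_{\Sph}G(x,\omega)\dd\omega&\le\bigg(\int G^{p_0}\,H\omega\cdot\omega\dd\omega\bigg)^{\frac1{p_0}}\bigg(\int(H\omega\cdot\omega)^{-\frac d2}\dd\omega\bigg)^{\frac1{p_0'}}\\
&\lesssim\big(\operatorname{tr}(HA(x))\big)^{\frac1{p_0}}(\det H)^{-\frac1{d+2}}.
\end{align*}
Taking $H=(A(x)+\varepsilon\,\mathrm{Id})^{-1}$ and letting $\varepsilon\to0$, we obtain
\[
\bigg(\int_{\Sph}G(x,\omega)\dd\omega\bigg)^{r_0}\lesssim(\det A(x))^{\frac1{d-1}}.
\]
As $\frac{p_0d}{d-1}=r_0$, Theorem \ref{t:serre} and \eqref{e:div} now give \eqref{e:brokendual}.
\end{proof}

\subsection{Dispersion along a path}
For $s_1\ne s_2$, write $\ell=|s_1-s_2|$ and
\[
N=\{s\in[0,2]:|s-s_1|\le\ell\},\qquad O=\{s\in[0,2]:|s-s_1|\ge2\ell\}.
\]
The next lemma plays the part of Wolff's two-ends reduction \cite{Wolff}, but involves no loss.

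\begin{lemma}\label{l:twoends}
If $\mu$ is a finite measure on $[0,2]$ without atoms and with total mass $L$, then
\[
L^{2m}\lesssim\iint\big(\mu(N)\mu(O)\big)^{m-1}\dd\mu(s_1)\dd\mu(s_2).
\]
\end{lemma}

\begin{proof}
Divide $[0,2]$ into six consecutive intervals of mass $L/6$, and let $J$ be a shortest one. Divide $J$ into three consecutive intervals $J_1,J_2,J_3$ of mass $L/18$. Suppose $s_1\in J_1$ and $s_2\in J_3$. Then $N\supset J_2$. Since $\ell\le|J|$, the complement of $O$ is covered by $J$ and at most two of the six intervals on each side of $J$. Thus $\mu(N)\ge L/18$ and $\mu(O)\ge L/6$, and it remains to integrate over $J_1\times J_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:line}]
We may assume that $g$ is bounded and compactly supported. Write $G=M_mg$ and $\Gamma(t)=\int_0^2G(s,t)\dd s$. Apply Lemma \ref{l:twoends} to $\mathrm d\mu=g(s,t+as)\dd s$, move the integrals in $s_1$ and $s_2$ outside, and replace $t$ by $t-as_1$. With the notation
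\[
g_s(t,a)=g(s,t+a(s-s_1)),
\]
it then suffices to prove, for each $s_1\ne s_2$, that
\begin{multline}\label{e:fixedpair}
\int_1^2\!\!\int_\R g_{s_1}g_{s_2}\bigg(\int_N\!\int_Og_sg_{s'}\dd s'\dd s\bigg)^{m-1}\dd t\dd a\\
\lesssim\int_\R G(s_1,\tau)G(s_2,\tau)\Gamma(\tau)^{2m-2}\dd\tau,
\end{multline}
because the integral of the right-hand side in $s_1$ and $s_2$ is $\int\Gamma^{2m}$.

For $\tau\in\R$, equip $Q_\tau=[\tau-\ell,\tau+\ell]\times[1,2]$ with normalised Lebesgue measure. We claim that
\begin{equation}\label{e:pair}
\|g_sg_{s'}\|_{L^m(Q_\tau)}\lesssim G(s,\tau)G(s',\tau)\qquad\text{if } s\in N,\ |s'-s|\ge\ell.
\end{equation}
To see this, change variables from $(t,a)$ to $u=t+a(s-s_1)$ and $u'=t+a(s'-s_1)$. The Jacobian is $|s'-s|$, and on $Q_\tau$ we have $|u-\tau|\le3\ell$ and $|u'-\tau|\le5|s'-s|$. Therefore
\[
\|g_sg_{s'}\|_{L^m(Q_\tau)}^m\le\frac1{2\ell}\int_{|u-\tau|\le3\ell}g(s,u)^m\dd u\cdot\frac1{|s'-s|}\int_{|u'-\tau|\le5|s'-s|}g(s',u')^m\dd u',
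\]
which gives \eqref{e:pair}.

The estimate \eqref{e:pair} applies to $(s,s')=(s_1,s_2)$ and to every $(s,s')\in N\times O$. By the inequalities of H\"older and Minkowski, the mean over $Q_\tau$ of the integrand on the left of \eqref{e:fixedpair} is at most
\[
\|g_{s_1}g_{s_2}\|_{L^m(Q_\tau)}\bigg(\int_N\!\int_O\|g_sg_{s'}\|_{L^m(Q_\tau)}\dd s'\dd s\bigg)^{m-1},
\]
which is $\lesssim G(s_1,\tau)G(s_2,\tau)\Gamma(\tau)^{2m-2}$. The integral of this mean over $\tau\in\R$ is exactly the left-hand side of \eqref{e:fixedpair}.
\end{proof}

\subsection{Conclusion of the proof}
Let $X_t(x,v)$ be the position component of $\Phi_t(x,v)$. For $w\ge0$ on $\Omega\times\R$, vanishing unless $t\in[0,1]$, the adjoint of $\rho$ is
\[
\rho^*w(x,v)=\int_\R w(X_t(x,v),t)\dd t,
\]
and we must prove
\begin{equation}\label{e:adjoint}
\|\rho^*w\|_{L^{2m}(\Omega\times\B)}\lesssim\|w\|_{L^{2m}_tL^{4m/3}_x}.
\end{equation}

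First consider $\frac12\le|v|\le1$. Write $v=\omega/a$ with $\omega\in\Sph$ and $a\in[1,2]$, and let $z=(x,\omega)$. Then
\[
\rho^*w(x,v)=a\int_0^1w(\gamma_z(s),as)\dd s.
\]
For $u\in[0,1]$, replacing $z$ by $\Phi_uz$ does not change the $L^{2m}$ norm of this function of $z$. After this replacement the function is at most $2\int_0^2w(\gamma_z(s),-au+as)\dd s$. We average in $u$ and put $t=-au$ to obtain
\[
\int_\Omega\int_{\frac12\le|v|\le1}(\rho^*w)^{2m}\lesssim\int\!\!\int_1^2\!\!\int_\R\bigg(\int_0^2w(\gamma_z(s),t+as)\dd s\bigg)^{2m}\dd t\dd a\dd z.
\]
Apply Proposition \ref{p:line} for each $z$, and then Proposition \ref{p:broken} for each $t$. The right-hand side is bounded by a constant times
\[
\int_\R\int\bigg(\int_0^2M_mw(\gamma_z(s),t)\dd s\bigg)^{2m}\dd z\dd t\lesssim\|M_mw\|_{L^{2m}_tL^{4m/3}_x}^{2m}=\|M(w^m)\|_{L^2_tL^{4/3}_x}^2.
\]
By the Fefferman--Stein inequality \cite{FS}, $M$ is bounded on $L^2_tL^{4/3}_x$. This proves \eqref{e:adjoint} for these velocities.

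If $2^{-j-1}\le|v|\le2^{-j}$ with $j\ge1$, then $\rho^*w(x,v)=2^j\rho^*w_j(x,2^jv)$, where $w_j(x,t)=w(x,2^jt)$. The contribution of these velocities to the constant in \eqref{e:adjoint} is therefore
\[
\lesssim2^{j(1-\frac{d+1}{2m})}=2^{-\frac{jd}{d+2}}.
\]
Summing in $j$ completes the proof of Theorem \ref{t:endpoint}.\qed

\section{Proof of Theorem \ref{t:diagonal}: the critical case $r=p$}\label{s:diagonal}

\subsection{Dyadic decomposition}
We measure the distance to the grazing set by
\[
\nu(x,v)=\big((v\cdot\nabla\phi(x))^2+|\phi(x)|\big)^{1/2},\qquad(x,v)\in\R^d\times\B,
\]
a variant of the kinetic distance of Guo \cite{Guo}. After multiplying $\phi$ by a small constant we may assume $\nu\le1$. Along a straight line $x=y+tv$, the derivative of $\nu^2$ is $O(|v\cdot\nabla\phi|)=O(\nu)$ almost everywhere. Hence
\begin{equation}\label{e:lipschitz}
|\nu(y+tv,v)-\nu(y+t'v,v)|\lesssim|t-t'|.
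\end{equation}
Also $|\nabla\phi|\gtrsim1$ wherever $|\phi|$ is small, so
\begin{equation}\label{e:slab}
|\{v\in\B:\nu(x,v)\le2\theta\}|\lesssim\theta\qquad(x\in\R^d,\ \theta>0).
\end{equation}

From now on $\theta$ ranges over $\{1,\frac12,\frac14,\dots\}$. Choose a smooth $\psi\ge0$, supported in $[\frac12,2]$, with $\sum_\theta\psi(u/\theta)=1$ for $0<u\le1$. Then $\rho=\sum_\theta\rho_\theta$, where
\[
\rho_\theta f(x,t)=\int_\B F(x,v,t)\,\psi(\nu(x,v)/\theta)\dd v.
\]
By \eqref{e:slab}, H\"older's inequality and $\|F(t)\|_p=\|f\|_p$, for each $t$ and $1<p<\infty$ we have
\begin{equation}\label{e:trivial}
\sum_\theta\theta^{1-p}\|\rho_\theta f(t)\|_{L^p(\Omega)}^p\lesssim\|f\|_p^p,\qquad\|\rho_\theta f\|_\infty\lesssim\theta\|f\|_\infty.
\end{equation}

\subsection{Comparison with free transport}
Partition $[0,1]$ into intervals $I$ of length $c\theta$, where $c$ is a small dyadic constant depending on $\phi$. Let $3I$ be the concentric triple of $I$. For $g$ on $\R^d\times\B$ and $(x,t)\in\R^d\times I$, define
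\[
R_{\theta}g(x,t)=\int_\B g(x-tv,v)\,\psi(\nu(x,v)/\theta)\dd v.
\]

\begin{lemma}\label{l:unfold}
There are functions $f_{\theta,I}$ on $\R^d\times\B$ such that $\rho_\theta f=R_\theta f_{\theta,I}$ on $\Omega\times I$ and, for $1\le p<\infty$,
\begin{equation}\label{e:unfold}
\|f_{\theta,I}\|_p\lesssim\|f\|_p,\qquad\sum_\theta\sum_I\theta\|f_{\theta,I}\|_p^p\lesssim\|f\|_p^p.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of $(y,v)$ for which there is $t_1\in I$ with $y+t_1v\in\Omega$ and $\nu(y+t_1v,v)\in[\frac\theta2,2\theta]$. If $c$ is small, \eqref{e:lipschitz} shows that $\nu\in[\frac\theta4,4\theta]$ along such a line for all $t\in3I$. We claim that
\[
J(y,v)=\{t\in3I:y+tv\in\Omega\}
\]
is an interval of length at least $|I|$.

Put $b(t)=\phi(y+tv)$, so that $|b''|\lesssim1$. If $|b'(t_1)|\ge\frac\theta4$, then $b$ is monotone on $3I$, and $J(y,v)$ is an interval containing $t_1$ and one end of $3I$. Otherwise $b(t_1)\ge\frac3{16}\theta^2$, while $b$ varies by $O(c\theta^2)$ on $3I$, so $J(y,v)=3I$. This proves the claim.

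For $t\in J(y,v)$ the line is a piece of a billiard trajectory, so $F(y+tv,v,t)$ is constant there. Define $f_{\theta,I}(y,v)$ to be this constant on $\mathcal L$, and zero elsewhere. Then $\rho_\theta f=R_\theta f_{\theta,I}$ on $\Omega\times I$. Integrating over $J(y,v)$ and changing variables to $x=y+tv$ gives
\[
c\theta\|f_{\theta,I}\|_p^p\le\int_{3I}\iint_{\Omega\times\B}\mathbf 1_{\{\theta/4\le\nu\le4\theta\}}|F|^p\dd x\dd v\dd t.
\]
The right-hand side is at most $3c\theta\|f\|_p^p$. The regions of integration have bounded overlap as $(\theta,I)$ varies, and \eqref{e:unfold} follows.
\end{proof}

\begin{lemma}\label{l:free}
Uniformly in $\theta$ and $I$,
\begin{equation}\label{e:half}
\|R_\theta g\|_{L^2(I;H^{1/2}(\R^d))}\lesssim\|g\|_2.
\end{equation}
Moreover, for $1<p<\infty$ and $P=\max\{p,p'\}$,
\begin{equation}\label{e:freep}
\|\Delta_hR_\theta g\|_{L^P_tL^p_x(I\times\R^d)}^P\lesssim|h|\,\theta^{(p-2)_+}\|g\|_p^P.
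\end{equation}
\end{lemma}

\begin{proof}
Without the cutoff, \eqref{e:half} is the classical averaging lemma \cite{GLPS}. Indeed, the space-time Fourier transform of $u=\int_\B g(x-tv,v)\dd v$ is $2\pi|\xi|^{-1}$ times the integral of $\widehat g(\xi,\cdot)$ over $\B\cap\{\tau+v\cdot\xi=0\}$, so the Cauchy--Schwarz inequality gives
\[
\int_\R|\widehat u(\xi,\tau)|^2\dd\tau\lesssim|\xi|^{-1}\int_\B|\widehat g(\xi,v)|^2\dd v,
\]
and also $\|u(t)\|_2\lesssim\|g\|_2$ for each $t$.

To include the cutoff, put $\chi(y,v,t)=\psi(\nu(y+tv,v)/\theta)$. By \eqref{e:lipschitz}, $|\partial_t\chi|\lesssim\theta^{-1}$. If $t_I$ is the left endpoint of $I$, then
\[
g\,\chi(\cdot,t)=g\,\chi(\cdot,t_I)+\int_I\mathbf 1_{\{t'<t\}}\,g\,\partial_t\chi(\cdot,t')\dd t'.
\]
Since $|I|\le\theta$, \eqref{e:half} follows from Minkowski's inequality.

Thus $\Delta_hR_\theta$ has norm $O(|h|^{1/2})$ from $L^2$ to $L^2_{t,x}$. It has norm $O(1)$ from $L^1$ to $L^\infty_tL^1_x$ and, by \eqref{e:slab}, norm $O(\theta)$ from $L^\infty$ to $L^\infty_{t,x}$. Interpolation gives \eqref{e:freep}.
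\end{proof}

We now sum over $I$ and $\theta$, using $\|f_{\theta,I}\|_p^P\lesssim\|f\|_p^{P-p}\|f_{\theta,I}\|_p^p$. With $\kappa=\min\{1,3-p\}$, the two lemmas give
\begin{equation}\label{e:layers}
\sum_\theta\theta^\kappa\|\Delta_h\rho_\theta f\|_{L^P_tL^p_x}^P\lesssim|h|\,\|f\|_p^P\qquad(1<p<\infty),
\end{equation}
and
\begin{equation}\label{e:layersH}
\sum_\theta\theta\int_0^1\|\rho_\theta f(t)\|_{H^{1/2}(\Omega)}^2\dd t\lesssim\|f\|_2^2.
\end{equation}

\subsection{The case $p\ne3$}
If $p>3$, then $P=p$ and $\kappa<0$. Hence \eqref{e:above} follows from \eqref{e:layers} by summing a geometric series.

If $1<p<3$, then $\kappa>0$, and we sum at each fixed time in the manner of Hedberg \cite{Hedberg}. Normalise $\|f\|_p=1$ and put
\[
E(t)=\sum_\theta\theta^\kappa\|\Delta_h\rho_\theta f(t)\|_{L^p(\Omega_h)}^P,
\]
so that $\int_0^1E\lesssim|h|$. Note that $\frac P{p'}+\kappa=2$, both for $p\le2$ and for $2<p<3$. By \eqref{e:trivial},
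\[
\|\Delta_h\rho f(t)\|_{L^p(\Omega_h)}\lesssim\sum_\theta\min\big\{\theta^{\frac1{p'}},(\theta^{-\kappa}E(t))^{\frac1P}\big\}\lesssim E(t)^{\frac1{2p'}},
\]
since the two bounds are equal when $\theta^2=E(t)$. Raising this to the power $2p'$ and integrating gives \eqref{e:below}.

\subsection{The case $p=3$}
Here we sum at each point. Put $E(x,t)=\sum_\theta\theta|\Delta_h\rho_\theta f(x,t)|^2$. By \eqref{e:trivial},
\[
|\Delta_h\rho f|\lesssim\sum_\theta\min\big\{\theta\|f\|_\infty,(\theta^{-1}E)^{\frac12}\big\}\lesssim(\|f\|_\infty E)^{\frac13}.
\]
Now \eqref{e:layers} with $p=2$ gives
\[
\|\Delta_h\rho f\|_{L^3_{t,x}}^3\lesssim|h|\,\|f\|_\infty\|f\|_2^2.
\]
We apply this to $f\mathbf 1_{S_k}$, where $S_k=\{2^k\le|f|<2^{k+1}\}$. Since $\sum_k2^k|S_k|^{1/3}\lesssim\|f\|_{L^{3,1}}$, we obtain \eqref{e:three}. This completes the proof of Theorem \ref{t:diagonal}.\qed

\subsection{Proof of Theorem \ref{t:L2}}
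As $\Omega$ is smooth, $H^{1/4}(\Omega)=(L^2(\Omega),H^{1/2}(\Omega))_{1/2,2}$. The $J$-method of real interpolation \cite[Chapter 3]{BL} shows that if $u=\sum_\theta u_\theta$, then
\[
\|u\|_{H^{1/4}}^2\lesssim\lambda^{-1}\sum_\theta\theta^{-1}\|u_\theta\|_{L^2}^2+\lambda\sum_\theta\theta\|u_\theta\|_{H^{1/2}}^2
\]
uniformly in $\lambda>0$. Take $u_\theta=\rho_\theta f(t)$, optimise in $\lambda$ and use \eqref{e:trivial}. We obtain
\[
\|\rho f(t)\|_{H^{1/4}(\Omega)}^4\lesssim\|f\|_2^2\sum_\theta\theta\|\rho_\theta f(t)\|_{H^{1/2}(\Omega)}^2,
\]
and the estimate follows from \eqref{e:layersH}. The two sharpness statements follow from the next section, since $\|\Delta_hu\|_{L^2(\Omega_h)}\lesssim|h|^\beta\|u\|_{H^\beta(\Omega)}$ for $0\le\beta\le1$.\qed

\section{Necessary conditions}\label{s:necessary}

Assume \eqref{e:main}. All our test functions are characteristic functions, so the conclusions also apply to the restricted estimate in Theorem \ref{t:main}(2).

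\subsection{Interior examples}
Choose $x_0$ and $t_0\in(0,1)$ with $B(x_0,4t_0)\subset\Omega$, and let $0<\varepsilon\ll t_0$. In the next two examples no particle meets the boundary before time $t_0$.

First let $f$ be the characteristic function of $B(x_0,2\varepsilon)\times\B$. For $0\le t\le\varepsilon$, we have $\rho f=|\B|$ on $B(x_0,\varepsilon)$ and $\rho f=0$ outside $B(x_0,3\varepsilon)$. Taking $|h|=4\varepsilon$ gives
\[
\varepsilon^{\frac1q+\frac dr-\beta}\lesssim\varepsilon^{\frac dp},\qquad\text{so}\qquad\beta\le\frac1q-d\delta.
\]

Next let $f$ be the characteristic function of the set of $(x,v)\in B(x_0,2t_0)\times\B$ for which the line $x+\R v$ meets $B(x_0,\varepsilon)$. This set has measure $\sim\varepsilon^{d-1}$. For $0\le t\le t_0$, we have $\rho f=|\B|$ on $B(x_0,\varepsilon)$, and $\rho f(x,t)\lesssim(\varepsilon/|x-x_0|)^{d-1}$ everywhere. Taking $|h|$ to be a large constant multiple of $\varepsilon$ gives
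\[
\varepsilon^{\frac dr-\beta}\lesssim\varepsilon^{\frac{d-1}p},\qquad\text{so}\qquad\beta\le\frac1p-d\delta.
\]

\subsection{The whispering gallery}
At a point of $\overline\Omega$ farthest from the origin, the boundary is touched by an enclosing sphere, so its second fundamental form is positive definite. After a rigid motion we may assume that this point is $0$, and that in a small ball $B(0,4t_0)$ the domain is given by
\[
\eta(x):=x_d-k(x')>0,
\]
where $k(0)=0$, $\nabla k(0)=0$ and $\nabla^2k$ is uniformly positive definite. As in Guo's velocity lemma \cite{Guo}, consider
\[
\alpha(x,v)=(v\cdot\nabla\eta)^2+2\eta\,\nabla^2k(v',v').
\]
For $x\in\Omega\cap B(0,4t_0)$ and $\frac12\le|v|\le1$ we have $\alpha\sim(v\cdot\nabla\eta)^2+\eta$, because $|v'|\gtrsim1$ whenever $|v\cdot\nabla\eta|$ is small. Reflections leave $\alpha$ unchanged, and between reflections
\[
\frac{\mathrm d\alpha}{\mathrm dt}=2\eta\,\nabla^3k(v',v',v')=O(\alpha).
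\]
Thus $\alpha$ changes by at most a constant factor in time $t_0$ along any such trajectory which starts in $B(0,2t_0)$, both forwards and backwards.

Let $\theta$ be small, and let $f$ be the characteristic function of
\[
\big\{(x,v):x\in\Omega\cap B(0,2t_0),\ \tfrac12<|v|<1,\ \alpha(x,v)<\theta^2\big\}.
\]
This set has measure $\sim\theta^3$. There are constants $c_1,C_1>0$ with the following two properties for $0\le t\le t_0$.
\begin{enumerate}
\item If $|x|<t_0$ and $0<\eta(x)<c_1\theta^2$, then $F(x,v,t)=1$ whenever $\frac12<|v|<1$ and $|v\cdot\nabla\eta(x)|<c_1\theta$. Hence $\rho f(x,t)\gtrsim\theta$.
\item If $|x|<4t_0$ and $\eta(x)>C_1\theta^2$, then $\rho f(x,t)=0$.
\end{enumerate}
Take $h=C_1\theta^2e_d$, so that $\eta(x+h)=\eta(x)+C_1\theta^2$. For each $t\in[0,t_0]$ we then have $|\Delta_h\rho f|\gtrsim\theta$ on a subset of $\Omega_h$ of measure $\sim\theta^2$. Therefore
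\[
\theta^{1+\frac2r-2\beta}\lesssim\theta^{\frac3p},\qquad\text{so}\qquad\beta\le\frac1{2p'}-\delta.
\]
The three examples together show that $\beta\le\beta^*$, and the proof of Theorem \ref{t:main} is complete.\qed

\end{document}
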